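\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}\def\eps{\varepsilon}
\def\bfx{{\mathbf x}}\def\bfy{{\mathbf y}}\def\bfh{{\mathbf h}}
\def\bfalp{{\boldsymbol\alpha}}
\def\calA{{\mathcal A}}\def\grA{{\mathfrak A}}\def\dbZ{{\mathbb Z}}

\begin{document}
\title[Paucity in thin sets]{On Vinogradov's mean value theorem:\\ paucity in thin sets\\ via repeated reflection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the diagonal solutions dominate Vinogradov's system of degree $k$ in $2s$ variables, with a power saving, when the variables are drawn from an arbitrary set of at least $X^\tau$ integers in $[1,X]$. This holds for $s\le \frac12k(k+1)(1-C/\log\log k)$, a range that is asymptotically best possible. More generally, the corresponding moments of a Weyl sum with arbitrary polynomially small coefficients are asymptotically Gaussian, and the exponents $1,\ldots,k$ may be replaced by any $k$ distinct natural numbers.
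\end{abstract}
\maketitle

\section{Introduction}
The main conjecture in Vinogradov's mean value theorem has been settled by Wooley \cite{W16,W19} and by Bourgain, Demeter and Guth \cite{BDG}. It determines the number of solutions of the underlying system up to a factor $X^\eps$, and so it leaves open whether the diagonal solutions outnumber the others. In this paper we answer that question in all but a vanishing proportion of the subcritical range. We do so for variables confined to any set of polynomial density, and indeed for general weights.

For a finite set $\calA$ of natural numbers, let $J_{s,k}(\calA)$ count the solutions of
\begin{equation}\label{1.1}
x_1^j+\ldots+x_s^j=y_1^j+\ldots+y_s^j\quad(1\le j\le k)
\end{equation}
with $x_i,y_i\in\calA$, and put $K=\frac12k(k+1)$. The diagonal solutions, in which $\bfy$ is a rearrangement of $\bfx$, number $s!|\calA|^s+O(|\calA|^{s-1})$. For $\calA=\{1,\ldots,X\}$, Ford and Wooley \cite[Theorem 1.1]{FW} obtained the bound $J_{s,k}(\calA)\ll X^{s+\eps}$ when $k\ge4$ and $s\le\frac14(k+1)^2$. By \cite{BDG,W19}, one now knows that
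\begin{equation}\label{1.2}
J_{s,k}(\calA)\ll X^\eps|\calA|^s\quad(s\le K)
\end{equation}
for every $\calA\subseteq[1,X]$. Diagonal behaviour ceases for $s>K$, since the full interval has $\gg X^{2s-K}$ solutions.

Throughout, we suppose that $k\ge3$, we write $C$ for a sufficiently large absolute constant, and we put
$$K^*=\Bigl(1-\frac{C}{\log\log k}\Bigr)K.$$

\begin{theorem}\label{t1}
Suppose that $s$ is an integer with $1\le s\le K^*$, and that $\tau>0$. There is a number $\delta=\delta(k,\tau)>0$ such that, for every set of integers $\calA\subseteq[1,X]$ with $|\calA|\ge X^\tau$, one has
$$J_{s,k}(\calA)=s!\,|\calA|^s\bigl(1+O_{k,\tau}(X^{-\delta})\bigr).$$
\end{theorem}

When $s\le k$, all solutions of \eqref{1.1} are diagonal. Vaughan and Wooley \cite{VW} established the paucity of non-diagonal solutions in an interval for $s=k+1$, and we know of no published result of this kind for larger $s$. Results for related systems may be found in \cite{W21}, and for systems of very high degree in work of Salberger and Wooley \cite{SW}. The recent advances of Wooley \cite{W26} and of Jeong and Oh \cite{JO} extend the main conjecture to weaker systems, but give upper bounds rather than asymptotic formulae in the diagonal range.

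No structure is required of $\calA$ in Theorem \ref{t1}. It may consist of the values of a polynomial, of integers with restricted digits, or of the $(\log X)^2$-smooth numbers. For sets as thin as these, a small power saving for the interval gives no information.

There is an analogue for weighted sums with general exponents. Fix integers $1\le d_1<\ldots<d_k$, and write $\gamma(x)=(x^{d_1},\ldots,x^{d_k})$ and $e(z)=e^{2\pi iz}$.

\begin{theorem}\label{t2}
Suppose that $s$ is an integer with $1\le s\le K^*$, and that $\tau>0$. There is a number $\delta=\delta(\mathbf d,\tau)>0$ with the following property. Whenever $(a_x)_{1\le x\le X}$ is a complex sequence with $\sum|a_x|^2=1$ and $\max|a_x|\le X^{-\tau}$, and $\bfh\in\dbZ^k$, one has
$$\int_{[0,1)^k}\Bigl|\sum_{1\le x\le X}a_xe(\bfalp\cdot\gamma(x))\Bigr|^{2s}e(-\bfalp\cdot\bfh)\,d\bfalp
=s!\,\mathbf 1_{\bfh=\mathbf 0}+O_{\mathbf d,\tau}(X^{-\delta}).$$
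\end{theorem}

Thus, for such sequences, the factor $X^\eps$ in the discrete restriction estimate \cite[Theorem 1.1]{W19} is replaced by the exact Gaussian constant. For $\bfh\ne\mathbf 0$ and constant weights, subconvex bounds for Vinogradov's system were found by Brandes and Hughes \cite{BH} and by Wooley \cite{W22}. Their method rests on translation invariance, which is not available here.

Both theorems follow from a multilinear estimate, whose proof occupies \S\S2 to 7.

\begin{theorem}\label{t3}
Suppose that $1\le m\le 2K^*$, that $c_1,\ldots,c_m$ are non-zero integers, and that $\tau>0$. There is a number $\delta=\delta(\mathbf d,\mathbf c,\tau)>0$ with the following property. Let $\calA_1,\ldots,\calA_m\subseteq[1,X]$ be sets of integers with $|\calA_1|\cdots|\calA_m|\ge X^\tau$, and let $\bfh\in\dbZ^k$. Then the number of solutions of
$$c_1\gamma(x_1)+\ldots+c_m\gamma(x_m)=\bfh$$
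in distinct integers $x_i\in\calA_i$ is $O_{\mathbf d,\mathbf c,\tau}\bigl(X^{-\delta}(|\calA_1|\cdots|\calA_m|)^{1/2}\bigr)$.
\end{theorem}

These results fall short of what one expects in three respects. We do not reach the whole range $s<K$. The theorems have content only when $k$ is very large. Finally, we give no value for $\delta$, and we allow it to depend on $\tau$.

In outline, the proof runs as follows. Take a family of solutions in $2s$ distinct variables that is as large as \eqref{1.2} permits, with $s$ minimal. Two solutions that agree in nearly half of their coordinates may be subtracted, and this produces another such family. We call this operation \emph{reflection}. We confine one variable to a residue class modulo $q$ and use reflection to duplicate it. In the model case of an interval, each copy costs a factor $q^{-1}$. When about $s$ copies are present, the remaining variables are so few that they behave independently, and yet they satisfy congruences to the moduli $q,q^2,\ldots,q^k$. This is impossible if fewer than $K$ copies have been paid for. The main difficulty is that copies may cancel in the subtraction, and Lemma \ref{l62} controls this loss.

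Repeated doubling of a similar kind was used by Lefmann, Pudl\'ak and Savick\'y \cite{LPS} to find short dependencies in sparse parity check matrices. Our treatment of the congruences goes back to Linnik \cite{Lin}. The only deep input is the mean value theorem itself. We deduce Theorems \ref{t1} and \ref{t2} in \S8.

\section{Preliminaries}
The monomials $x^{d_1},\ldots,x^{d_k}$ have linearly independent derivatives, and hence non-vanishing Wronskian. So \cite[Theorem 1.1]{W19} shows that, for $1\le j\le K$ and all complex $a_x$,
\begin{equation}\label{2.1}
\int_{[0,1)^k}\Bigl|\sum_{1\le x\le X}a_xe(\bfalp\cdot\gamma(x))\Bigr|^{2j}d\bfalp\ll_{\mathbf d,\eps}X^\eps\Bigl(\sum_{1\le x\le X}|a_x|^2\Bigr)^j.
\end{equation}
We use this in the following form.

\begin{lemma}\label{l21}
Let $j\le K$, let $b_1,\ldots,b_j$ be non-zero integers, and let $B_i\subseteq[1,X]$. Then the system $\sum_{i=1}^jb_i(\gamma(x_i)-\gamma(y_i))=\mathbf 0$ has $O(X^\eps|B_1|\cdots|B_j|)$ solutions with $x_i,y_i\in B_i$.
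\end{lemma}

\begin{proof}
Apply orthogonality, H\"older's inequality and \eqref{2.1}, noting that multiplication by $b_i$ preserves Haar measure on the torus.
\end{proof}

We also need a standard regularisation device (compare \cite{ANSTV}).

\begin{lemma}\label{l22}
Let $\phi_1,\ldots,\phi_R$ be maps on a finite non-empty set $Z$, and put $L=1+\log_2|Z|$. There is a subset of $Z$, of size at least $|Z|/(2L^R)$, on which the non-empty fibres of each $\phi_j$ have sizes within a factor $4RL^R$ of one another.
\end{lemma}

\begin{proof}
There are numbers $M_j$, and a set $Z'$ of at least $|Z|/L^R$ points, such that the fibre of $\phi_j$ in $Z$ through each point of $Z'$ has size in $[M_j,2M_j)$. Thus $|\phi_j(Z')|\le|Z|/M_j$. Delete from $Z'$, as long as is possible, a fibre of some $\phi_j$ having fewer than $M_j/(2RL^R)$ surviving points. At most $|Z|/(2L^R)$ points are lost in all.
\end{proof}

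From here until the end of \S7, we suppose that Theorem \ref{t3} fails for some $\mathbf d$, $\mathbf c$ and $\tau$. Since $K^*>0$ and $C$ is large, we may assume that $k$ is large. There is a sequence of examples, with $X\to\infty$, having at least $X^{-o(1)}(|\calA_1|\cdots|\calA_m|)^{1/2}$ solutions. We fix this sequence, together with a non-principal ultrafilter along which all limits are taken. Sets of integers, sets of tuples and moduli may vary along the sequence, and assertions about them need hold only on a set belonging to the ultrafilter. Index sets, coefficients and dimensions do not vary.

For a non-empty set $Z$ of size $X^{O(1)}$, define
$$\dim Z=\lim\frac{\log|Z|}{\log N},$$
where $N=X$ until the end of \S4. The dimension of a finite union is the largest of the dimensions of its parts. We say that $Z$ is \emph{uniform} for a map $\phi$ when every non-empty fibre of $\phi$ has size $N^{o(1)}|Z|/|\phi(Z)|$. By Lemma \ref{l22}, we can arrange uniformity for $O(\sqrt{\log N})$ maps at once by passing to a subset of the same dimension. If $Z$ is uniform for $\phi$ and $\psi$, and $\psi$ is a function of $\phi$, then each value of $\psi$ arises from $N^{\dim\phi(Z)-\dim\psi(Z)+o(1)}$ values of $\phi$.

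A \emph{configuration} consists of a finite index set $I$, coefficients $b_i\in\{\pm c_1,\ldots,\pm c_m\}$, \emph{ranges} $B_i\subseteq[1,X]$, and a non-empty set $Z\subseteq\prod_{i\in I}B_i$ of tuples with distinct entries on which $\sum_{i\in I}b_i\gamma(x_i)$ is constant. It is \emph{balanced} when this constant is $\mathbf 0$. For $S\subseteq I$, write
$$\pi_S(\bfx)=(x_i)_{i\in S},\qquad\Sigma_S(\bfx)=\sum_{i\in S}b_i\gamma(x_i),$$and
$$w(S)=\sum_{i\in S}\dim B_i,\qquad\rho(S)=\dim\pi_S(Z),\qquad\sigma(S)=\dim\Sigma_S(Z).$$
The \emph{defect} of the configuration is
$$\Delta=w(I)-2\dim Z.$$
Our sequence of examples is a configuration with $\Delta\le0$ and $w(I)\ge\tau$.

A configuration is \emph{regular} when the sets $\pi_{\{i\}}(Z)$ are pairwise disjoint, and $Z$ is uniform for all the maps $\pi_S$, $\Sigma_S$ and $(\Sigma_S,x_i)$. Every configuration contains a regular one of the same dimension. To see this, colour the integers at random with the elements of $I$, keep those tuples in which each $x_i$ has colour $i$, and apply Lemma \ref{l22}.

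In a regular configuration one has
\begin{equation}\label{2.2}
\rho(S\cup T)+\rho(S\cap T)\le\rho(S)+\rho(T).
\end{equation}
Indeed, a point of $\pi_S(Z)$ has no more extensions to $\pi_{S\cup T}(Z)$ than its restriction to $S\cap T$ has extensions to $\pi_T(Z)$. We define the \emph{closure} of $S$ by
$$\overline S=\{i\in I:\rho(S\cup\{i\})=\rho(S)\}.$$
It follows from \eqref{2.2} that $\rho(\overline S)=\rho(S)$. In particular, if $\rho(S)<\dim Z$ then $\overline S\ne I$.

\section{The reflection process}
The next lemma describes our basic operation, to which we refer as \emph{reflection in $S$}.

\begin{lemma}\label{l31}
Let $Z$ be a regular configuration of defect $\Delta$. Suppose that $S\subseteq I$ and $|S|\le K$, and put $T=I\setminus S$. Then
\begin{equation}\label{3.1}
2\rho(T)-\sigma(T)\ge w(T)-\Delta.
\end{equation}
Suppose in addition that $\overline S\ne I$ or $\rho(T)>\sigma(T)$. Then there is a non-empty set $T'$ with $I\setminus\overline S\subseteq T'\subseteq T$, and a regular balanced configuration of defect at most $2\Delta$ that is indexed by two copies of $T'$, each index keeping its range.
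\end{lemma}

\begin{proof}
The sums $\Sigma_S$ and $\Sigma_T$ determine one another. Hence $\sigma(S)=\sigma(T)$ and
$$\dim Z\le\rho(S)+\rho(T)-\sigma(T).$$
The set $\mathcal E$ of pairs $(\bfx,\bfy)\in\pi_T(Z)^2$ with $\Sigma_T(\bfx)=\Sigma_T(\bfy)$ has dimension $2\rho(T)-\sigma(T)$. The analogous set for $S$ has dimension $2\rho(S)-\sigma(S)$, which is at most $w(S)$ by Lemma \ref{l21}. Thus $2\dim Z\le w(S)+\dim\mathcal E$, and this is \eqref{3.1}.

Classify the pairs in $\mathcal E$ according to the set $T'=\{i\in T:x_i\ne y_i\}$, and choose a class of full dimension. If $\rho(T)>\sigma(T)$, then the pairs with $\bfx=\bfy$ form a set of smaller dimension, and so $T'$ is non-empty.

Next suppose that $i\notin\overline S$, and put $\kappa=\rho(S\cup\{i\})-\rho(S)>0$. Each fibre of $\Sigma_T$ in $Z$ contains a fibre of $\pi_S$, and on the latter $x_i$ takes $N^{\kappa+o(1)}$ values. The image of $(\Sigma_T,x_i)$ therefore has dimension at least $\sigma(T)+\kappa$. By uniformity, the pairs in $\mathcal E$ with $x_i=y_i$ have dimension at most $\dim\mathcal E-\kappa$. It follows that $i\in T'$.

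Finally, delete from the chosen pairs the coordinates indexed by $T\setminus T'$. The remaining entries are distinct, and satisfy $\sum_{i\in T'}b_i(\gamma(x_i)-\gamma(y_i))=\mathbf 0$. The resulting set has dimension at least
$$\dim\mathcal E-w(T\setminus T')\ge w(T')-\Delta.$$
Its defect is at most $2\Delta$, and we may pass to a regular subset.
\end{proof}

Let $\grA$ be a finite collection of sets of positive dimension. The \emph{level} of $\grA$ is the least natural number $s$, if there is one, for which there is a balanced configuration with $2s$ indices, with ranges in $\grA$, and with defect at most $0$.

By Descartes' rule of signs, a non-zero real polynomial with at most $k$ terms has at most $k-1$ positive zeros, counted with multiplicity. The vectors $\gamma(x)$ at any $k$ distinct positive points are consequently independent, and so $s>k/2$.

Only finitely many systems of equations give rise to balanced configurations with fewer than $2s$ indices and with ranges in $\grA$. There is therefore a number $\delta_0\in(0,1]$ such that every such configuration with $2j$ indices, where $1\le j<s$, has defect at least $2\delta_0$. This forces small sets of variables to be nearly independent.

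\begin{lemma}\label{l32}
Let $\grA$ have level $s$, and put $t=s-1$. Let $Z$ be a regular configuration with ranges in $\grA$ and defect $\Delta<\delta_0$.

\noindent{\rm(i)} If $|T|\le t$ and $|I\setminus T|\le K$, then $\rho(T)=\sigma(T)$.

\noindent{\rm(ii)} Suppose that $t\le|I|\le K+t$. Then $\rho(S)\ge w(S)-\Delta$ whenever $|S|\le t$, and $\rho(S)=\dim Z$ whenever $|S|\ge|I|-t$.
\end{lemma}

\begin{proof}
If (i) were false, then reflection in $I\setminus T$ would contradict the choice of $\delta_0$.

For the first claim of (ii), enlarge $S$ to a set $T$ of size $t$. By (i) and \eqref{3.1} we have $\rho(T)\ge w(T)-\Delta$, while $\rho(S)\ge\rho(T)-w(T\setminus S)$. For the second claim, we may suppose that $T=I\setminus S$ has size $t$. Then $\dim Z\le\rho(S)+\rho(T)-\sigma(T)=\rho(S)$.
\end{proof}

\section{Conditioning the ranges}
Our first use of reflection is to replace the sets $\calA_i$ by a single set. Implicit constants in this section are absolute.

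\begin{lemma}\label{l41}
One of the sets $\calA_i$ has positive dimension and level at most $\frac12m+O(\log k)$.
\end{lemma}

\begin{proof}
In the original configuration, we may fix the variables whose ranges have dimension zero without changing the defect. Delete these indices, let $\grA$ be the collection of remaining ranges, and pass to a regular subset. List the indices in decreasing order of $\dim B_i$, and let $S$ consist of the last $\lceil|I|/2\rceil-1$ of them. Then
$$\rho(S)\le w(S)<\tfrac12w(I)\le\dim Z.$$
Reflection in $S$ shows that $\grA$ has a level $s_1\le\frac12m+1$. All configurations in the rest of this proof have $2s_1+O(\log k)$ indices. Since $m\le2K^*$, the size conditions in Lemmata \ref{l31} and \ref{l32} will be met.

Take a regular balanced configuration with $2s_1$ indices, ranges in $\grA$, and defect at most $0$. Order its indices as above, and repeat the operation just described. At each step an index has either two descendants or none, and these inherit its place in the list. After $j$ steps there are $2(s_1+g_j)$ indices, where $0\le g_j\le j$, the lower bound being a consequence of the definition of $s_1$. In the next step, therefore, at most $j+1$ of the first $s_1+g_j+1$ indices have no descendant.

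Let $y_j$ be the number of descendants, after $j$ steps, of the first five indices. As long as $y_j\le s_1+g_j+1$, we have $y_{j+1}\ge2(y_j-j-1)$, so that $y_j-2j-4$ at least doubles. This quantity is initially $1$. Hence $y_j>s_1+g_j+1$ for some $j=O(\log k)$, and after one more step every index descends from the first five. At least one fifth of the indices now have a common range $\calA$.

Let $f$ be the number of the other indices, so that $f\le\frac85s_1+O(\log k)$. Choose a set $S$ of $s_1-2$ indices containing as many of these as possible. Lemma \ref{l32}(ii) gives $\overline S=S$, so we may reflect in $S$. This replaces $f$ by $2\max\{f-s_1+2,0\}$. After one such step we have $f\le\frac65s_1+O(\log k)$, after two we have $f\le\frac25s_1+O(\log k)$, and after three $f=0$. The number of indices is still $2s_1+O(\log k)$, and the defect is still at most $0$.
\end{proof}

We fix the set $\calA$ supplied by Lemma \ref{l41}. From now on we take $N=|\calA|$, which multiplies all dimensions by a positive constant. Thus $\dim\calA=1$ and $X=N^{O(1)}$. Let $s$ be the level of $\{\calA\}$, put $t=s-1$, and let $\delta_0$ be the associated constant. Write
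$$n=\lfloor\tfrac12\log\log k\rfloor\quad\text{and}\quad\eta=8/n.$$
Since $C$ is large and $k/2<s\le K^*+O(\log k)$, the number $\eta$ is small, and
\begin{equation}\label{4.1}
(1+10\eta)s\le K\quad\text{and}\quad\log_2s\ge2^{2n+2}n.
\end{equation}

Choose the natural number $j$ for which $2^{-j}(1+8\eta)s$ lies in $[2^nn,2^{n+1}n)$. Let $v$ be the least odd integer not smaller than this number, and put $W=2^jv$. Then
\begin{equation}\label{4.2}
2^nn\le v\le2^{n+2}n\quad\text{and}\quad(1+8\eta)s\le W\le(1+9\eta)s\le K-2.
\end{equation}
Finally, let $r$ be the least natural number for which the set $\mathcal J=\{k-r+1,\ldots,k\}$ satisfies $\sum_{j\in\mathcal J}j>W$. Then $1\notin\mathcal J$. Also $(r-1)k/2\le W\le2s$, and since $k/2<s\le k^2$, we have
\begin{equation}\label{4.3}
r\le6s/k\le s^{4/5}.
\end{equation}

\section{The congruence obstruction}
Let $Z_0$ be a balanced configuration with $2s$ indices, all of range $\calA$, and with $\dim Z_0\ge s$. Write $\gamma^{[l]}=\gamma^{(l)}/l!$, a vector of polynomials with integer coefficients. For $\bfx\in Z_0$, let $D(\bfx)$ be the product of all the determinants
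\begin{equation}\label{5.1}
\det\bigl(\gamma^{[1]}(x_i),\ldots,\gamma^{[j-1]}(x_i),\gamma'(x_{i_j}),\ldots,\gamma'(x_{i_k})\bigr),
\end{equation}
with $j\in\mathcal J$ and with $i,i_j,\ldots,i_k$ distinct. If one of these were zero, then a non-trivial linear combination of the components of $\gamma'$ would have $k$ positive zeros, contrary to Descartes' rule. Hence $1\le|D(\bfx)|\le N^{O(1)}$.

Put $M=\exp(\sqrt{\log N})$. For each $\bfx$ there is a prime in $(M,2M]$ not dividing $D(\bfx)$. Since $M=N^{o(1)}$, we may pass to a subset of $Z_0$ of the same dimension on which one prime $p$ serves for all $\bfx$, and on which $\bfx$ is constant modulo $p$. Passing to a further subset, we may suppose that $Z_0$ is regular, and is uniform for all the maps $\bfx\mapsto x_i\bmod p^l$. Here only $O(\sqrt{\log N})$ values of $l$ need be considered, because these maps determine $x_i$ once $p^l>X$.

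Put $Y_i=\pi_{\{i\}}(Z_0)$. By Lemma \ref{l32}(ii) we have $\dim Y_i=1$. For $\xi\ge0$, let $\beta_i(\xi)$ be the dimension of the image of $Y_i$ modulo $p^{\lfloor\xi\log N/\log p\rfloor}$, and put $\beta=\min_i\beta_i$. The function $\beta$ is non-decreasing and $1$-Lipschitz. It vanishes at $0$, and equals $1$ for large $\xi$. The next lemma finds a scale at which $\beta$ grows almost linearly or faster. This is our substitute for the equidistribution of an interval in residue classes.

\begin{lemma}\label{l51}
There is a number $\xi>0$ such that $\theta=\beta(\xi)$ satisfies
\begin{equation}\label{5.2}
\theta\le\frac{\delta_0}{4K}\quad\text{and}\quad\sum_{j\in\mathcal J}\beta(j\xi)>W\theta.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\xi_1$ with $\beta(\xi_1)=\delta_0/(4K)$, and $\kappa\in(0,1)$ with $\sum_{j\in\mathcal J}j^\kappa\ge W$. For some $\lambda>0$ one has $\beta(\xi)\ge\lambda\xi^\kappa$ on $[\xi_1,k\xi_1]$. If the lemma is false, then
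$$W\beta(\xi)\ge\sum_{j\in\mathcal J}\beta(j\xi)\quad(0<\xi\le\xi_1).$$
Since $\mathcal J\subseteq[2,k]$, induction on $l$ extends the bound $\beta(\xi)\ge\lambda\xi^\kappa$ to $[2^{-l}\xi_1,k\xi_1]$. For small $\xi$ this contradicts the bound $\beta(\xi)\le\xi$.
\end{proof}

Fix such a number $\xi$, and put $q=p^{\lfloor\xi\log N/\log p\rfloor}$. By uniformity, every residue class modulo $q^j$ contains at most
\begin{equation}\label{5.3}
N^{1-\beta(j\xi)+o(1)}
\end{equation}
elements of any $Y_i$. Choose an index $i_0$ with $\beta_{i_0}(\xi)=\theta$, and an element $a\in Y_{i_0}$. Then the set
$$P=\{x\in Y_{i_0}:x\equiv a\ ({\rm mod}\ q)\}$$
has dimension $1-\theta$.

For $1\le V\le W$, a \emph{$V$-configuration} is a regular balanced configuration, with a positive even number of indices, that has the following properties.
\begin{itemize}
\item Each index is either \emph{marked}, and has range $P$, or is \emph{unmarked of type $i$} for some $i\ne i_0$, and has range $Y_i$.
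\item At most $V$ indices are marked, and at most $V$ have any one type.
\item The defect is at most $V\theta$.
\end{itemize}
We always denote the number of indices by $2(t+G)$, the number of marked indices by $\ell$, and the set of unmarked indices by $F$. When $2V\le W$, reflection turns a $V$-configuration into a $2V$-configuration.

If all the ranges of a $V$-configuration are enlarged to $\calA$, then its defect becomes at most $2V\theta\le\delta_0/2$. It follows that $G\ge1$, and that Lemma \ref{l32} applies. In particular, provided that $t+2G\le K$, we have
\begin{align}
|S|-\tfrac12\le\rho(S)\le|S|&\qquad(|S|\le t),\label{5.4}\\
\rho(S)=\dim Z\ge t+G-\tfrac12&\qquad(|S|\ge t+2G).\label{5.5}
\end{align}

\begin{lemma}\label{l52}
There is no $V$-configuration in which $|F|\le t$ and $F$ contains indices of $r$ distinct types.
\end{lemma}

\begin{proof}
Suppose that $Z$ is such a configuration. Since $\ell\le W\le K$, it follows from Lemma \ref{l32}(i) that $\rho(F)=\sigma(F)$. We apply \eqref{3.1} with the ranges $P$ and $Y_i$, and obtain
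\begin{equation}\label{5.6}
\rho(F)\ge|F|-W\theta.
\end{equation}

Select $r$ unmarked variables of distinct types, and call them $y_j$ $(j\in\mathcal J)$. We claim that $y_j$ is determined modulo $q^j$ by the unmarked variables other than $y_j,\ldots,y_k$. Consider two points of $Z$ that agree in those variables, and subtract the corresponding equations. By Taylor expansion about $a$, the contribution of the marked variables is congruent modulo $q^j$ to an integral combination of $\gamma^{[1]}(a),\ldots,\gamma^{[j-1]}(a)$. For $l\ge j$, the two values $y_l$ and $y_l'$ are congruent modulo $p$. Hence $\gamma(y_l)-\gamma(y_l')=(y_l-y_l')\mathbf v_l$, for an integral vector $\mathbf v_l\equiv\gamma'(y_l)\pmod p$. Thus, for certain integers $z_l$, one has
$$\sum_{l=1}^{j-1}z_l\gamma^{[l]}(a)+\sum_{l=j}^kb_l(y_l-y_l')\mathbf v_l\equiv\mathbf 0\pmod{q^j},$$
where $b_l$ is the coefficient attached to $y_l$. The determinant of these $k$ vectors is congruent modulo $p$ to one of the determinants \eqref{5.1}, and so is prime to $p$. Since $p$ is large, we also have $p\nmid b_j$. Therefore $y_j\equiv y_j'\pmod{q^j}$, as claimed.

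We now count $\pi_F(Z)$ by choosing first the unselected variables, and then the $y_j$ in increasing order of $j$. By \eqref{5.3}, this gives
$$\rho(F)\le|F|-\sum_{j\in\mathcal J}\beta(j\xi).$$
In view of \eqref{5.2}, this contradicts \eqref{5.6}.
\end{proof}

It remains to construct a configuration of the kind that Lemma \ref{l52} forbids.

\section{Chains, and the selection step}
Each reflection doubles $V$. In order to finish with $V$ no larger than $W$, we must therefore begin from the appropriate odd value.

\begin{lemma}\label{l61}
There is a $v$-configuration with $\ell=v$ and $G=2v-1$.
\end{lemma}

\begin{proof}
The points of $Z_0$ with $x_{i_0}\in P$ form a set of dimension at least $s-\theta$. This set contains a $1$-configuration $Z$ of the same dimension, with $i_0$ marked. Partition its indices into sets $U,T,U'$, with $|U|=|U'|=t-1$, $|T|=4$ and $i_0\in T$.

A \emph{chain} is a sequence $\bfx^1,\ldots,\bfx^v$ in $Z$ with the following two properties. First, the point $\bfx^{j+1}$ agrees with $\bfx^j$ on $U'$ when $j$ is odd, and on $U$ when $j$ is even. Secondly, the $4v$ coordinates indexed by $T$ are distinct.

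Given $\bfx^1,\ldots,\bfx^j$, the first condition places $\bfx^{j+1}$ in a fibre of size at least $N^{2-\theta+o(1)}$. By \eqref{5.4}, prescribing one coordinate indexed by $T$ reduces the size of this fibre by a factor at least $N^{1/2+o(1)}$. The second condition therefore excludes a negligible proportion of the choices. Hence the set of chains has dimension at least
$$s-\theta+(v-1)(2-\theta)=t+2v-1-v\theta.$$

On taking the alternating sum of the equations satisfied by the $\bfx^j$, we find that
$$\Sigma_U(\bfx^1)+\sum_{j=1}^v(-1)^{j-1}\Sigma_T(\bfx^j)+\Sigma_{U'}(\bfx^v)=\mathbf 0.$$
This equation involves $2(t+2v-1)$ distinct integers, of which $v$ are marked. These integers determine all the sums $\Sigma_U(\bfx^j)$ and $\Sigma_{U'}(\bfx^j)$. By Lemma \ref{l32}(i), they arise from only $N^{o(1)}$ chains. We have thus obtained a balanced configuration of defect at most $v\theta$, and we pass to a regular subset.
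\end{proof}

Reflection in a set $S$ of $t+u$ unmarked indices leads to new parameters $V'=2V$ and $G'\le2G-u$. We wish to take $u$ comparable with $G$, so as to reduce the ratio $G/V$. The danger is that marked indices in $\overline S$ may be lost. The next lemma keeps this loss small in comparison with $u$.

\begin{lemma}\label{l62}
Let $Z$ be a $V$-configuration with $v\le V\le s^{1/5}$ and $\eta V<G\le2V$. Then there are an integer $u$ with $2^{-n-3}G\le u<2G$, and a set $S\subseteq F$ of size $t+u$, such that $\overline S\ne I$ and $\overline S$ contains at most $\eta u$ marked indices.
\end{lemma}

\begin{proof}
Suppose that the conclusion is false. By \eqref{4.1} we have $t+2G\le K$, so that \eqref{5.4} and \eqref{5.5} are available. Also $|F|\ge2t-V\ge t+s/2$, and \eqref{4.2} gives $G>2^{n+3}$.

Put $g=\lfloor2^{-n-2}G\rfloor$, so that $g\ge2^{-n-3}G$. Define $u_0=h_0=g$, and
$$b_j=\lceil\eta u_j\rceil,\qquad u_{j+1}=2u_j+b_j+g,\qquad h_{j+1}=2h_j+2g.$$
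Then $h_j=(3\cdot2^j-2)g\le\frac34G$ for $0\le j\le n$, whereas
\begin{equation}\label{6.1}
u_n\ge(2+\eta)^ng=(1+4/n)^n2^ng\ge2^{n+4}g\ge2G.
\end{equation}

For $0\le j\le n$, call a set $S\subseteq F$ \emph{$j$-small} when $|S|=t+u_j$ and $\rho(S)\le t+h_j$. Such a set has $\rho(S)<\dim Z$. Hence $\overline S\ne I$, and \eqref{5.5} shows that $u_j<2G$. By our supposition, the set $E(S)$ of marked indices in $\overline S$ has at least $b_j$ elements.

Let $\varpi_j$ be the proportion of the $(t+u_j)$-subsets of $F$ that are $j$-small. We prove by induction that
\begin{equation}\label{6.2}
\varpi_j\ge2^{-(\ell+1)(2^j-1)}\quad(0\le j\le n).
\end{equation}
The case $j=n$ gives $u_n<2G$, contrary to \eqref{6.1}, and so this will complete the proof.

Plainly $\varpi_0=1$. Suppose that \eqref{6.2} holds for some $j<n$. Then $u_j<2G$, and so the number $y=u_j+b_j+g$ is at most $4G$, and $t+u_{j+1}\le|F|$. Choose a set $B\subseteq F$ of size $t-b_j-g$ uniformly at random. Then choose $S$ and $S'$ independently, each by adjoining to $B$ a uniformly random $y$-subset of $F\setminus B$. There are $2^\ell$ possibilities for $E(S)$. By Cauchy's inequality, the probability that $S$ and $S'$ are both $j$-small and that $E(S)=E(S')$ is at least $2^{-\ell}\varpi_j^2$. The probability that $S\setminus B$ and $S'\setminus B$ have $g$ or more elements in common is at most
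$$\binom yg\Bigl(\frac{2y}s\Bigr)^g\le\Bigl(\frac{32G^2}s\Bigr)^g\le s^{-g/2}.$$

Suppose that the first of these events occurs and the second does not. Let $E$ be a subset of $E(S)$ of size $b_j$. The set $(S\cap S')\cup E$ has at most $t$ elements. On applying \eqref{2.2} to $S\cup E$ and $S'\cup E$, and then using \eqref{5.4}, we obtain
$$\rho(S\cup S')\le2(t+h_j)-|S\cap S'|-b_j+\tfrac12.$$
Whatever the outcome, adjoin to $S\cup S'$ a further $|S\cap S'|-|B|$ elements of $F$, chosen at random. The resulting set $S''$ has size $t+u_{j+1}$, and by symmetry it is uniformly distributed. In the circumstances just described, it satisfies
$$\rho(S'')\le2(t+h_j)-|B|-b_j+\tfrac12=t+2h_j+g+\tfrac12\le t+h_{j+1}.$$
We conclude that
$$\varpi_{j+1}\ge2^{-\ell}\varpi_j^2-s^{-g/2}.$$
Finally, since $\ell+1\le2V<nG/4$, it follows from \eqref{4.1} that
$$\tfrac12g\log_2s\ge2^{n-2}nG\ge2^n(\ell+1).$$
Thus $s^{-g/2}\le2^{-(\ell+1)2^n}$, and \eqref{6.2} follows with $j+1$ in place of $j$.
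\end{proof}

\section{The iterative process}
We first apply Lemma \ref{l62} repeatedly, so as to make $G/V$ small.

\begin{lemma}\label{l71}
There is a $V$-configuration for which $V/v$ is a power of $2$, and
$$v\le V\le s^{1/5},\qquad G\le\eta V,\qquad\ell\ge(1-4\eta)V.$$
\end{lemma}

\begin{proof}
Begin with the configuration of Lemma \ref{l61}. While $G>\eta V$, reflect in the set $S$ supplied by Lemma \ref{l62}, noting that $|S|<t+2G\le K$. The new parameters satisfy
$$V'=2V,\qquad G'\le2G-u,\qquad\ell'\ge2(\ell-\eta u).$$
Hence $(\ell-2\eta G)/V$ does not decrease, and it remains at least $1-4\eta$. Meanwhile $G/V$, which is initially less than $2$, is multiplied at each step by a factor not exceeding $1-2^{-n-4}$. After at most $2^{n+4}n$ steps, therefore, we have $G\le\eta V$. Throughout these steps, \eqref{4.1} and \eqref{4.2} give
$$\log_2V\le2^{n+5}n\le\tfrac15\log_2s,$$
so that each application of Lemma \ref{l62} is legitimate.
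\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Take the configuration of Lemma \ref{l71}. It has at least $2t-V\ge s$ unmarked indices, and so at least $s/V\ge s^{4/5}$ types occur. By \eqref{4.3}, at least $r$ types occur. Moreover, since $|F|=2t+2G-\ell$ and $\eta V\ge2$, we have
\begin{equation}\label{7.1}
G+1\le2\eta V\quad\text{and}\quad|F|\le2(t-1)-(1-7\eta)V.
\end{equation}

Among the $V$-configurations that satisfy \eqref{7.1}, in which at least $r$ types occur, and for which $W/V$ is a power of $2$, choose one with $V$ maximal. By Lemma \ref{l52} we have $|F|>t$. Since $(1-7\eta)W\ge s$ by \eqref{4.2}, it follows from \eqref{7.1} that $V\ne W$, and hence that $2V\le W$. Also
$$t+2G\le s+4\eta W\le K,$$
so that \eqref{5.4} holds.

Set aside $r$ unmarked indices of distinct types, and let $S$ consist of $\min\{t-1,|F|-r\}$ other unmarked indices. By \eqref{5.4} we have $\overline S=S$. Reflection in $S$ therefore gives a $2V$-configuration indexed by two copies of $I\setminus S$, and at least $r$ types occur in it.

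If $|S|=|F|-r$, then the new configuration has $2r\le t$ unmarked indices, contrary to Lemma \ref{l52}. Otherwise $|S|=t-1$. In this case both $G+1$ and $2(t-1)-|F|$ are doubled, so that \eqref{7.1} continues to hold, contrary to the maximality of $V$. The sequence of examples postulated in \S2 therefore cannot exist.
\end{proof}

\section{Application to mean values}
\begin{proof}[Proof of Theorem \ref{t2}]
By orthogonality, the integral is the sum of $\prod_ia_{x_i}\overline{a_{y_i}}$ over the solutions of
$$\sum_{i=1}^s(\gamma(x_i)-\gamma(y_i))=\bfh.$$
Diagonal solutions occur only when $\bfh=\mathbf 0$, and they then contribute
$$s!+O\Bigl(\sum_x|a_x|^4\Bigr)=s!+O(X^{-2\tau}).$$

Classify the other solutions according to the pattern of equalities among the $2s$ variables, and collect together equal terms. A value whose total coefficient is zero occurs at least twice, and summation over it contributes a factor at most $\sum|a_x|^2=1$. It therefore suffices to bound $O(1)$ sums of the shape
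$$\sum|a_{z_1}\cdots a_{z_m}|,$$
taken over the solutions of $c_1\gamma(z_1)+\ldots+c_m\gamma(z_m)=\bfh$ in distinct integers. Here $1\le m\le2s$ and $1\le|c_i|\le s$.

The terms in which some $|a_{z_i}|\le X^{-2s-1}$ contribute $O(X^{-1})$. Divide the remaining integers into $O(\log X)$ classes, on each of which $|a_z|$ varies by a factor at most $2$. On a class $\calA$ one has $|a_z|\le2|\calA|^{-1/2}$. Now assign to each $z_i$ a class $\calA_i$. If $|\calA_1|\cdots|\calA_m|\ge X^{\tau/2}$, then Theorem \ref{t3} shows that the corresponding terms contribute $O(X^{-\delta})$. Otherwise there are fewer than $X^{\tau/2}$ terms, each at most $X^{-\tau}$. The theorem follows on summing over the $O((\log X)^m)$ assignments and reducing $\delta$.
\end{proof}

Theorem \ref{t1} is the case of Theorem \ref{t2} in which $d_j=j$, $\bfh=\mathbf 0$ and $a_x=|\calA|^{-1/2}\mathbf 1_{\calA}(x)$, with $\tau/2$ in place of $\tau$.

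\end{document}
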